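# The Zakharov system on closed manifolds: the energy space in dimension three, and global well-posedness below the ground state in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Zakharov system is unconditionally locally well-posed in the energy space on $\mathbb T^3$, and more generally on every closed Riemannian 3-manifold. In the energy-critical dimension four, we prove global well-posedness on every closed manifold for all $H^2\times H^1$ data below the mass-corrected Euclidean ground-state threshold.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d\in\{3,4\}$, and let $D=\sqrt{-\Delta}$. The Zakharov system is
$$iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2 .$$
If $n_t(0)$ has mean $\beta$, the substitution $(u,n)\mapsto(e^{i\beta t^2/2}u,\,n-\beta t)$ makes that mean zero. With $V=n+iD^{-1}n_t$, the system is then equivalent to
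$$iu_t+\Delta u=nu,\qquad iV_t-DV=D|u|^2,\qquad n=\operatorname{Re}V. \tag{Z}$$
Smooth solutions conserve the mass $\|u\|_2^2$ and the energy
$$E(u,V)=\|\nabla u\|_2^2+\tfrac12\|V\|_2^2+\int_M n|u|^2 .$$
The energy space is $H^1\times L^2$.

### Previous results

On $\mathbb R^3$, well-posedness in the energy space is due to Bourgain and Colliander [BC], and unconditional uniqueness to Masmoudi and Nakanishi [MN]. On $\mathbb R^4$, small data were treated in [BGHN]. Candy, Herr and Nakanishi [CHN] proved global well-posedness below the ground state, and Candy and Nakanishi [CN] recently proved scattering there.

On tori, the energy space has been reached only for $d\le2$; see Kishimoto [K1, K2]. For $d\ge3$ and data in $H^s\times H^l$, [K1] requires $l>d/2-1$. The best known result is that of Kinoshita, Nakamura and Sanwal [KNS]; see also the November 2026 account in [W]. Using decoupling, they prove local well-posedness on the line $s=l+\frac12$ for
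$$l>0\ \text{ on }\mathbb T^3,\qquad l>\tfrac14\ \text{ on }\mathbb T^4 .$$
The energy controls none of these norms. To my knowledge, two problems have remained open: well-posedness in the energy space on $\mathbb T^3$, and global well-posedness on $\mathbb T^4$, even for smooth data of small energy.

### New results

**Theorem 1.** *Let $d=3$ and $r>0$. There is $T=T(r,M)>0$ such that all data with $\|u_0\|_{H^1}+\|V_0\|_2\le r$ generate a solution of (Z) in $C([-T,T];H^1\times L^2)$. It conserves mass and energy and depends continuously on the data. On any interval $I\ni0$ there is at most one distributional solution in $L^\infty(I;H^1\times L^2)$ with these data. The solution is global if $\|u_0\|_2$ is sufficiently small in terms of $r$ and $M$.*

On $\mathbb T^3$ the solution map is not $C^2$ when $l<0$ [K1], so $l=0$ is the natural endpoint.

For $d=4$, let $W=(1+|x|^2/8)^{-1}$ and $\kappa=\|W^2\|_{L^2(\mathbb R^4)}$. The sharp Sobolev inequality on $\mathbb R^4$ is $\kappa\|f\|_4^2\le\|\nabla f\|_2^2$, and the ground state $(W,-W^2)$ has energy $\kappa^2/2$. By Hebey and Vaugon [HV], there is $c_0=c_0(M)>0$ such that
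$$\kappa\|f\|_{L^4(M)}^2\le\|\nabla f\|_2^2+c_0\|f\|_2^2. \tag{1.1}$$

**Theorem 2.** *Let $d=4$, and let $(u_0,V_0)\in H^2\times H^1$ satisfy*
$$E(u_0,V_0)+c_0\|u_0\|_2^2<\kappa^2/2,\qquad \|V_0\|_2<\kappa. \tag{1.2}$$
*Then (Z) has a global solution in $C(\mathbb R;H^2\times H^1)$. It is unique in $L^\infty_{\rm loc}(\mathbb R;H^2\times H^1)$ and depends continuously on the data, uniformly on compact time intervals.*

Apart from the mass term, (1.2) is the condition of [CHN]. The $H^2\times H^1$ norm is unrestricted. I do not prove uniqueness for merely $H^1\times L^2$ data in dimension four.

### Method

The starting point is the work of Song, Xue and Zhang [SXZ] on the quadratic Schrödinger system on $\mathbb T^6$. Their key observation is that unbalanced quadratic interactions at frequency $N$ have modulation of size $N^2$, so the lossy Strichartz estimates of a compact domain have to be sharp only for balanced interactions. The same holds for (Z) whenever the two Schrödinger frequencies are unbalanced. I also use their mass-corrected energy trapping, which appears earlier in [Y].

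For balanced interactions I use spectral cluster estimates and the fact that a wave of frequency $N$ varies only on the time scale $1/N$. In dimension four, a direct proof that the wave cannot concentrate replaces the profile decomposition.

Several other devices are borrowed: semiclassical time intervals [BGT1], potentials in $L^p_xL^\infty_t$ (see [G]), normal forms for (Z) [GN], the perturbative treatment of non-concentrating waves [CHN], and a second-order energy in the style of [SS].

## 2. Preliminaries

The letters $N,K,A,A',R$ denote dyadic numbers $\ge1$, and $L=i\partial_t+\Delta$. Fix a smooth even $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $S_N=\chi(D/N)$, $P_1=S_1$ and $P_N=S_N-S_{N/2}$. "Spectrum" refers to $D$. We write $L^pL^q=L^p_tL^q_x$ and display the subscripts when the order is reversed. For an interval $I$ with $|I|\le1$, set
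$$\|m\|_{\mathcal W^l(I)}=\|m\|_{L^\infty(I;H^l)}+\|m_t\|_{L^\infty(I;H^{l-1})},\qquad \mathcal T_I(m,f,g)=\int_I\!\int_M mf\bar g .$$

We use the Sobolev embedding and product theorems, and the following known facts.

**(F1)** (Functional calculus; see [BGT1].) For even $\psi\in C_c^\infty(\mathbb R)$, the kernel of $\psi(D/N)$ is $O(N^d(1+N\operatorname{dist}(x,y))^{-k})$ for every $k$, uniformly over bounded families of $\psi$. Bernstein's inequalities hold, and $\|\Delta^{-1}(1-S_N)\|_{L^p\to L^p}\lesssim N^{-2}$. For $2\le p<\infty$,
$$\|f\|_p^2\lesssim\sum_N\|P_Nf\|_p^2,\qquad \|\nabla f\|_p^2\lesssim\sum_N N^2\|P_Nf\|_p^2 .$$

**(F2)** (Frequency localization of products; see [BGT2, §2].) There is a dyadic $C_0$ with the following property. If $f,g$ have spectrum in $[0,N]$ and $h$ has spectrum in $[C_0N,\infty)$, then for every $k$,
$$\Big|\int fgh\Big|\lesssim_k N^{-k}\|f\|_2\|g\|_2\|h\|_{H^{-k}} .$$

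**(F3)** ([BGT1], [KT].) There is $\alpha\in(0,1]$ such that $\|e^{it\Delta}P_N\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$ for $|t|\le2\alpha/N$. On intervals of length at most $2\alpha/N$, functions with spectrum in $[0,2N]$ obey the Euclidean homogeneous and inhomogeneous Strichartz estimates, endpoints included.

**(F4)** (Sogge [So].) If $f$ has spectrum in $[\lambda,\lambda+1]$ and $q=\frac{2(d+1)}{d-1}$, then $\|f\|_q\lesssim(1+\lambda)^{1/q}\|f\|_2$.

**(F5)** (Wave dispersion; see [Ka].) There is $T_0\in(0,1]$ such that, for $\psi\in C_c^\infty(0,\infty)$ and $|t|\le T_0$,
$$\|e^{itD}\psi(D/N)\|_{L^1\to L^\infty}\lesssim N^d(1+N|t|)^{-(d-1)/2}.$$

**(F6)** (Ionescu–Jerison [IJ].) If $\nu\in L^2(\mathbb R^4)$ is real, then $-\Delta+\nu$ has no positive eigenvalue.

Let $\mathcal J_N$ be the partition of $\mathbb R$ into the intervals $[j\alpha/N,(j+1)\alpha/N)$. Fix a Schwartz function $\zeta$ with $|\zeta|\ge1$ on $[0,2]$ and $\operatorname{supp}\hat\zeta\subset[-1,1]$. The Fourier transform in time is normalized so that $i\partial_t$ becomes $\tau$.

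**Lemma 2.1.** *(a) If $\phi$ has spectrum in $[N/2,2N]$, $|J|\le2/N$ and $q$ is as in (F4), then*
$$\|e^{it\Delta}\phi\|_{L^q_xL^2_t(J)}\lesssim N^{1/q-1/2}\|\phi\|_2 .$$
*(b) If $l\le0$ and $J\subset I$, then $\|S_Nm\|_{L^2_xL^\infty_t(J)}\lesssim N^{-l}(1+N|J|)\|m\|_{\mathcal W^l(I)}$.*

*Proof.* (a) We may assume $J\subset[0,2/N]$. For each $\tau$, the time Fourier transform of $\zeta(Nt)e^{it\Delta}\phi$ has spectrum in $\{\mu\in[N/2,2N]:|\mu^2-\tau|\le N\}$. This is an interval of length $O(1)$. By Plancherel, Minkowski and (F4), the left side is $\lesssim N^{1/q}\|\zeta(Nt)e^{it\Delta}\phi\|_{L^2L^2}$, which gives the claim.

(b) Use $\sup_J|f|\le|f(t_0)|+\int_J|f_t|$ pointwise in $x$. ∎

### Approximate solutions

We use the regularized system
$$Lu=nu,\qquad n=S_R\operatorname{Re}V,\qquad iV_t-DV=DS_R|u|^2, \tag{$Z_R$}$$
with data $(S_Ru_0,S_RV_0)$. It has smooth local solutions by contraction. They are global: mass conservation bounds $S_R|u|^2$ in every norm, so $u$ solves a linear equation whose potential is smooth and bounded on bounded time intervals. The energy, with this $n$, is conserved. Moreover,
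$$V(t)=e^{-itD}V(0)-iS_R\mathcal D(t),\qquad \mathcal D(t)=\int_0^te^{-i(t-s)D}D|u(s)|^2\,ds. \tag{2.1}$$
Since $n_t=S_RD\operatorname{Im}V$, we have $\|n\|_{\mathcal W^l}\lesssim\|V\|_{L^\infty H^l}$. The same bound holds for solutions of (Z) and their differences. Both systems are invariant under $(u,V)(t)\mapsto(\bar u,\bar V)(-t)$, so we argue forward in time.

### A uniqueness criterion

Let $(u_j,V_j)$, $j=1,2$, be solutions of (Z) in $L^\infty(H^1\times L^2)$ with the same data. Such solutions are weakly continuous in time. The difference $w=u_1-u_2$ satisfies
$$Lw=n_1w+(n_1-n_2)u_2 . \tag{2.2}$$
For $I=[0,T]$ put
$$\delta=\delta(T)=\|w\|_{L^\infty(I;L^2)}+\|V_1-V_2\|_{L^\infty(I;H^{-1/2})}.$$

**Lemma 2.2.** *Suppose that for $j=1,2$ and all $m\in\mathcal W^0(I)$,*
$$|\mathcal T_I(m,u_j,w)|\le\epsilon(T)\,\delta\,\|m\|_{\mathcal W^{-1/2}(I)}, \tag{2.3}$$
*where $\epsilon(T)\to0$ as $T\to0$. Then $\delta(T)=0$ for small $T$.*

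*Proof.* We may assume $\epsilon$ is nondecreasing. Since $n_1$ is real,
$$\|w(t)\|_2^2=2\operatorname{Im}\mathcal T_{[0,t]}(n_1-n_2,u_2,w)\lesssim\epsilon(T)\delta^2 .$$
Next, $|u_1|^2-|u_2|^2=u_1\bar w+w\bar u_2$. Pair the Duhamel formula for $V_1-V_2$ with a smooth $\phi$. The function $s\mapsto De^{i(t-s)D}\phi$ has $\mathcal W^{-1/2}$ norm $\lesssim\|\phi\|_{H^{1/2}}$, so $\|V_1-V_2\|_{L^\infty H^{-1/2}}\lesssim\epsilon(T)\delta$. Hence $\delta\lesssim(\epsilon^{1/2}+\epsilon)\delta$. ∎

By a continuation argument, (2.3) implies uniqueness on the whole interval of existence.

## 3. Dimension three

Let $(\tau,\mu)$ be the joint spectral variables of $(i\partial_t,D)$ on $L^2(\mathbb R\times M)$. Define
$$\omega=(1+|\tau|+\mu^2)^{1/2},\qquad a=1+\frac{|\tau-\mu^2|}{\omega},\qquad\|f\|_{s,b}=\|\omega^sa^b\hat f\|_{L^2}.$$
From now on $b=3/5$.

A *block of type $(N,A)$* is a function spectrally supported where $N\le\omega<2N$ and $A\le a<2A$. On this set $\mu<2N$, $|\tau-\mu^2|\le4AN$ and $A\lesssim N$. If $A\le N/64$, then also
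$$\mu\ge N/2,\qquad\tau\ge N^2/4. \tag{3.1}$$
In this section $f_N$ denotes the part of $f$ where $N\le\omega<2N$.

**Lemma 3.1.** *A block $f$ of type $(N,A)$ with unit $L^2$ norm satisfies*
$$\|f\|_{L^\infty L^2}\lesssim(AN)^{1/2},\qquad\|f\|_{L^2L^\infty}\lesssim NA^{1/2},\qquad\sum_{J\in\mathcal J_N}\|f\|_{L^4_xL^2_t(J)}^2\lesssim N^{1/2}A .$$

*Proof.* Let $\zeta_J(t)=\zeta(N(t-\inf J))$. Then $\sum_J\|\zeta_Jf\|_{L^2L^2}^2\lesssim1$. Fourier inversion and Cauchy–Schwarz give
$$\zeta_Jf=\int_{|\sigma|\le5AN}e^{-i\sigma t}e^{it\Delta}h_\sigma\,d\sigma,\qquad\int\|h_\sigma\|_2\,d\sigma\lesssim(AN)^{1/2}\|\zeta_Jf\|_{L^2L^2}.$$
The first estimate follows. The $L^2L^6$ estimate in (F3) and Bernstein give $\|e^{it\Delta}h_\sigma\|_{L^2(J;L^\infty)}\lesssim N^{1/2}\|h_\sigma\|_2$, which proves the second. If $A\le N/64$, the third follows from (3.1) and Lemma 2.1(a). Otherwise it follows from Minkowski and the Bernstein bound $\|f\|_{L^2L^4}\lesssim N^{3/4}$. ∎

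**Lemma 3.2.** *Let $-1\le l\le0$, $\|m\|_{\mathcal W^l(I)}\le1$ and $K\le N$. Then $|\mathcal T_I(m,f_N,g_K)|$ is bounded by a constant times each of*
$$N^{-l}\big(K^{3/2}N^{-1}+KN^{-b}\big)\|f_N\|_{0,b}\|g_K\|_{0,b}, \tag{3.2}$$
$$N^{-l}KN^{b-1}\|f_N\|_{0,b_1}\|g_K\|_{0,b_2}\quad\text{for }\{b_1,b_2\}=\{b,1-b\}, \tag{3.3}$$
$$|I|N^5\|f_N\|_{0,0}\|g_K\|_{0,0}. \tag{3.4}$$
*By conjugation, the same bounds hold for $\mathcal T_I(m,g_K,f_N)$.*

*Proof.* The bound (3.4) follows from Bernstein's inequality in space and time.

For the others, let $f,g$ be blocks of types $(N,A)$ and $(K,A')$ with unit norm. By (F2), we may replace $m$ by $S_{2C_0N}m$ with an error $O(N^{-10})$. Then
$$\|m\|_{L^\infty L^2}+N^{-1}\|m_t\|_{L^\infty L^2}\lesssim N^{-l}.$$

*Case 1: $K>N/64$.* Apply Hölder's inequality in $L^2_xL^\infty_t\times L^4_xL^2_t\times L^4_xL^2_t$ on each $J\cap I$, $J\in\mathcal J_N$. Lemmas 2.1(b) and 3.1 give
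$$|\mathcal T_I(m,f,g)|\lesssim N^{-l}K^{3/2}N^{-1}(AA')^{1/2}. \tag{3.5}$$

*Case 2: $K\le N/64$ and $A\le N/64$.* By (3.1), $f\bar g$ has time frequency of size $N^2$. Thus $f\bar g=\partial_th$, where $h$ is the time convolution of $f\bar g$ with a kernel of $L^1$ norm $O(N^{-2})$. Bernstein and Lemma 3.1 give
$$\|h\|_{L^1L^2}\lesssim N^{-2}K^{3/2},\qquad\|h\|_{L^\infty L^2}\lesssim N^{-2}(AN)^{1/2}K^{3/2}(A'K)^{1/2}.$$
Integration by parts on $I$ gives
$$|\mathcal T_I(m,f,g)|\lesssim N^{-l}\big(\|h\|_{L^\infty L^2}+N\|h\|_{L^1L^2}\big),$$
so (3.5) holds again.

*Case 3: $K\le N/64<A$.* Now $A\sim N$, and
$$|\mathcal T_I(m,f,g)|\le\|m\|_{L^\infty L^2}\|f\|_{L^2L^2}\|g\|_{L^2L^\infty}\lesssim N^{-l}K(A')^{1/2}.$$

Since $b>1/2$, summing over $A$ and $A'$ proves (3.2). In all three cases the bound is $\lesssim N^{-l}KN^{-1/2}(AA')^{1/2}$. This proves (3.3), because $\sum_{A\lesssim N}A^{b-1/2}\lesssim N^{b-1/2}$. ∎

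The next lemma shows that weak solutions automatically belong to these spaces.

**Lemma 3.3.** *Let $s\in\{0,1\}$, $n\in\mathcal W^0(I)$ and $Lf=nf+G$ on $I$. Suppose*
$$Y=\|f\|_{L^\infty(I;H^s)}+\|G\|_{L^\infty(I;H^{s-1})}<\infty .$$
*Then $f$ has an extension to $\mathbb R\times M$ with $\|f\|_{s,b}\lesssim(1+\|n\|_{\mathcal W^0})^2\,Y$, uniformly in $I$.*

*Proof.* Extend $f$ from the endpoints of $I$ by the free flow. Multiply by a smooth time cutoff at unit scale which equals $1$ on $I$. Then $Lf=1_Inf+G'$ with $\|G'\|_{L^2H^{s-1}}\lesssim Y$.

We have $\|nf\|_{H^{s-8/5}}\lesssim\|n\|_2\|f\|_{H^s}$, because $L^1\subset H^{-8/5}$ and $L^{3/2}\subset H^{-1/2}$. Also
$$\omega^2\lesssim1+\mu^2+\frac{|\tau-\mu^2|^2}{1+\mu^2},\qquad\omega^{s-9/25}a^b=\omega^s(a\omega^{-3/5})^{3/5}\le2\omega^s+\omega^{s-8/5}|\tau-\mu^2|.$$
It follows that
$$\|f\|_{s,0}+\|f\|_{s-9/25,b}\lesssim(1+\|n\|_{\mathcal W^0})Y .$$
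Let $g$ have compact spectral support in $(\tau,\mu)$. Since $\min(N_1,N_2)\le N_1^sN_2^{1-s}$, (3.3) gives
$$|\mathcal T_I(n,f_{N_1},g_{N_2})|\lesssim\max(N_1,N_2)^{-1/25}\|n\|_{\mathcal W^0}\|f\|_{s-9/25,b}\|g\|_{1-s,1-b}.$$
By summation and duality,
$$\|1_Inf\|_{s-1,b-1}\lesssim\|n\|_{\mathcal W^0}\|f\|_{s-9/25,b}.$$
Finally, the definition of $a$ gives $\|f\|_{s,b}\le\|f\|_{s,0}+\|Lf\|_{s-1,b-1}$. ∎

In the next two proofs the extensions lie in $L^2H^1$ and $m\in L^\infty L^2$. This justifies expanding $\mathcal T_I$ into dyadic pieces.

**Proposition 3.4.** *Solutions of (Z) in $L^\infty(H^1\times L^2)$ are unique.*

*Proof.* We verify (2.3). By Lemma 3.3 on one fixed interval, $u_j$ has an extension independent of $T$ for which $c_N=\|(u_j)_N\|_{1,b}$ lies in $\ell^2$. We have
$$\|(n_1-n_2)u_2\|_{H^{-1}}\lesssim\|n_1-n_2\|_{H^{-1/2}}\|u_2\|_{H^1}.$$
So Lemma 3.3, applied to (2.2) on $[0,T]$, gives an extension of $w$ with $\|w\|_{0,b}\lesssim\delta$.

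Let $\|m\|_{\mathcal W^{-1/2}}\le1$, $N=\max(N_1,N_2)$ and $K=\min(N_1,N_2)$. By (3.2) and (3.4),
$$|\mathcal T_I(m,(u_j)_{N_1},w_{N_2})|\lesssim\min\big\{(K/N)^{1/2}+N^{-1/10},\,TN^5\big\}\,c_{N_1}\|w_{N_2}\|_{0,b}.$$
The matrix $(K/N)^{1/2}+N^{-1/10}$ is bounded on $\ell^2$. By dominated convergence, the sequence $\sum_{N_1}\min\{\cdots\}c_{N_1}$ therefore tends to $0$ in $\ell^2_{N_2}$ as $T\to0$. Cauchy–Schwarz gives (2.3). ∎

**Proposition 3.5.** *If $\|u_0\|_{H^1}+\|V_0\|_2\le r$, the solutions of $(Z_R)$ are bounded by $C(r)$ in $H^1\times L^2$ for $|t|\le T(r)$, uniformly in $R$.*

*Proof.* Let $\|m\|_{\mathcal W^{-1}([0,T])}\le1$. By (3.2) and (3.4),
$$|\mathcal T_{[0,T]}(m,u,u)|\lesssim\sum_{K\le N}\min(N^{-1/2},TN^5)\|u\|_{1,b}^2\lesssim T^{1/12}\|u\|_{1,b}^2 .$$
Duality in (2.1) and Lemma 3.3 then give, on $[0,T]$,
$$\|V\|_{L^\infty L^2}\le r+CT^{1/12}(1+\|V\|_{L^\infty L^2})^4\|u\|_{L^\infty H^1}^2 .$$
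Conservation of mass and energy and the Gagliardo–Nirenberg inequality give
$$\|u\|_{H^1}^2\le C(r)+C(r)\|V\|_2\|u\|_{H^1}^{3/2}.$$
Thus $\|u\|_{H^1}\le C(r)$ as long as $\|V\|_2\le2r$. A continuity argument finishes the proof. ∎

## 4. Dimension four

### 4.1. A linear estimate

**Lemma 4.1.** *Let $I=[0,T]$ and $Lz=G_0+G_1+P_NG_2$, where $z,G_0,G_1$ have spectrum in $[N/2,2N]$. Then, on $I$,*
$$\begin{aligned}\|z\|_{L^2L^4}\lesssim{}&\|z(0)\|_2+N^{1/2}\|z\|_{L^2L^2}+N^{-1/2}\|G_0\|_{L^2L^2}+\|G_1\|_{L^2L^{4/3}}\\&+N^{-1/15}\Big(\sum_{J\in\mathcal J_N}\|G_2\|^2_{L^{15/11}_xL^2_t(J\cap I)}\Big)^{1/2}.\end{aligned}$$

*Proof.* On the first interval $J$, use Duhamel's formula from time $0$. On each later interval, start from a time in the preceding interval at which $\|z\|_2^2$ is at most its average there. Apply (F3) and sum the squares. It remains to show that, on an interval of length $2\alpha/N$,
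$$\Big\|\int_{s<t}e^{i(t-s)\Delta}P_NG(s)\,ds\Big\|_{L^2L^4}\lesssim N^{-1/15}\|G\|_{L^{15/11}_xL^2_t}.$$

As in [KT], use a Whitney decomposition of $\{s<t\}$. It consists of squares $J'\times J''$ with dyadic side $\ell\ge N^{-2}$ and $\operatorname{dist}(J',J'')\sim\ell$, and a remainder on which $|t-s|\lesssim N^{-2}$. Bernstein, Young and Minkowski bound the operator norm of the remainder by $N^{29/15}N^{-2}=N^{-1/15}$.

The operator belonging to one square obeys two bounds.

- From $L^{10/7}_xL^2_t$ to $L^2L^{32/9}$ its norm is $\lesssim N^{-1/5}\ell^{1/16}$. This follows from the dual of Lemma 2.1(a), the Strichartz pair $(16/7,32/9)$, and Hölder in time.
- From $L^1_xL^2_t$ to $L^2L^\infty$ its norm is $\lesssim\ell^{-1}$, by the dispersive estimate.

Complex interpolation with weights $8/9$ and $1/9$ gives the norm $N^{-1/15}(N^2\ell)^{-1/18}$ from $L^{15/11}_xL^2_t$ to $L^2L^4$.

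At a fixed scale each interval occurs in $O(1)$ squares. Also, by Minkowski,
$$\sum_{J'}\|G\|^2_{L^{15/11}_xL^2_t(J')}\le\|G\|^2_{L^{15/11}_xL^2_t}.$$
So the same bound holds for the sum over all squares of side $\ell$. Summing over $\ell$ proves the claim. ∎

### 4.2. Large potentials that do not concentrate

In §§4.2–4.3, $u$ and the real function $n$ are smooth on $I\times M$, where $I=[0,T]$ and $T\le T_0$. We assume
$$Lu=nu,\qquad\|u\|_{L^\infty H^1}+\|n\|_{\mathcal W^0(I)}\le\Lambda. \tag{4.1}$$
Implicit constants may depend on $\Lambda$.

**Proposition 4.2.** *There is $\eta=\eta(\Lambda)>0$ with the following property. If $\|S_Nn\|_{L^\infty(I\times M)}\le\eta N^2$ for all $N\ge N_0$, then, with $C=C(\Lambda,N_0)$,*
$$\int_I\|u\|_8^2\le C,\qquad\int_I\|\nabla u\|_4^2\le C+C\int_I\big(\|u\|_{H^{3/2}}^2+\|n\|_{H^{1/2}}^2\|u\|_8^2\big).$$

*Proof.* For $r\in\{\frac12,1\}$ put $x_r=\|N^r\|P_Nu\|_{L^2L^4}\|_{\ell^2_N}$, which is finite. By (F1), $\|u\|_{L^2L^8}\lesssim x_{1/2}$ and $\|\nabla u\|_{L^2L^4}\lesssim x_1$. Put
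$$Y_{1/2}=1,\qquad Y_1=1+\|u\|_{L^2H^{3/2}}+\big\|\,\|n\|_{H^{1/2}}\|u\|_8\big\|_{L^2(I)}.$$
Let $c_1=1/(4C_0)$, and let $\varepsilon\le c_1$ be a negative power of $2$. We prove
$$x_r\le\big(C\varepsilon^{1/2}+C_\varepsilon\eta^{1/30}\big)x_r+C_{\varepsilon,N_0}Y_r, \tag{4.2}$$
where $C$ and $C_\varepsilon$ do not depend on $N_0$. Choosing $\varepsilon$ and then $\eta$ small gives the proposition.

The frequencies $N<\max(N_0,1/\varepsilon)$ contribute at most $C_{\varepsilon,N_0}$. For the others, write
$$u^{\rm lo}=S_{\varepsilon N}u,\qquad u^{\rm hi}=(1-S_{N/\varepsilon})u,\qquad u^{\rm mid}=u-u^{\rm lo}-u^{\rm hi}.$$
Remove the nonresonant interaction with $u^{\rm lo}$ by setting $v_N=\Delta^{-1}P_N(nu^{\rm lo})$ and $z_N=P_Nu-v_N$. Then
$$Lz_N=P_N(nu^{\rm mid})+P_N(nu^{\rm hi})-i\Delta^{-1}P_N\big(n_tu^{\rm lo}+nu^{\rm lo}_t\big).$$
Apply Lemma 4.1, multiply by $N^r$ and take the $\ell^2_N$ norm. The main part of the first source term is treated as $P_NG_2$, and everything else as $G_1$. Errors from (F2) contribute $O_\varepsilon(1)$.

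*Data and $L^2L^2$ terms.* The function $P_Nu$ contributes $O(Y_r)$. Also
$$N^r\|v_N(0)\|_2\lesssim N^{-1}\sum_{K\le N}K^2\|P_Ku(0)\|_2,$$
which is bounded in $\ell^2$.

*The corrector.* We have $\|v_N\|_4+N^{1/2}\|v_N\|_2\lesssim N^{-1}\|P_N(nu^{\rm lo})\|_2$. For $r=\frac12$, use
$$\|nu^{\rm lo}\|_2\lesssim\|u^{\rm lo}\|_\infty\lesssim\sum_{K\le\varepsilon N}K\|P_Ku\|_4 .$$
This contributes $O(\varepsilon^{1/2}x_{1/2})$. For $r=1$, (F2) and Bernstein give
$$\|P_N(nu^{\rm lo})\|_2\lesssim N^{1/2}\|(1-S_{c_1N})n\|_2\|u\|_8+N^{-10}.$$
This contributes $O(Y_1)$.

*The term $n_tu^{\rm lo}$.* By (F2), its $L^{4/3}$ norm after applying $\Delta^{-1}P_N$ is $\lesssim N^{-2}\|S_{2C_0N}n_t\|_2+N^{-10}$. Since $n_t$ is bounded in $H^{-1}$, it contributes $O(1)$.

*The term $nu^{\rm lo}_t$.* Since $u_t=i\Delta u-inu$,
$$\|\Delta^{-1}P_N(nu_t^{\rm lo})\|_{4/3}\lesssim N^{-2}\sum_{K\le\varepsilon N}\big(K^2\|P_Ku\|_4+K\|P_K(nu)\|_2\big).$$
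The contribution is $\lesssim\varepsilon^{2-r}(x_r+\|nu\|_{L^2H^{r-1}})$. Here
$$\|nu\|_{H^{-1/2}}\lesssim\|nu\|_{8/5}\lesssim\|u\|_8,\qquad \|nu\|_2\lesssim\|n\|_{H^{1/2}}\|u\|_8 .$$
So the contribution is $O(\varepsilon x_r+Y_r)$.

*The term $nu^{\rm hi}$.* Its $L^{4/3}$ norm is $\lesssim\sum_{K>N/\varepsilon}\|P_Ku\|_4$. It contributes $O(\varepsilon^rx_r)$.

*The term $nu^{\rm mid}$.* By (F2), replace $n$ by $\tilde n=S_{2C_0N/\varepsilon}n$. On $J\cap I$, with $J\in\mathcal J_N$, interpolate Lemma 2.1(b) with the hypothesis:
$$\|\tilde n\|_{L^{60/29}_xL^\infty_t}\le\|\tilde n\|_{L^2_xL^\infty_t}^{29/30}\|\tilde n\|_{L^\infty_{t,x}}^{1/30}\le C_\varepsilon\eta^{1/30}N^{1/15}.$$
By Hölder and Minkowski,
$$N^{-1/15}\|\tilde nu^{\rm mid}\|_{L^{15/11}_xL^2_t(J\cap I)}\le C_\varepsilon\eta^{1/30}\|u^{\rm mid}\|_{L^2(J\cap I;L^4)}.$$
This contributes $C_\varepsilon\eta^{1/30}x_r$ and completes the proof of (4.2). ∎

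### 4.3. The wave does not concentrate

In addition to (4.1), assume
$$\|n\|_{L^\infty L^2}\le B<\kappa. \tag{4.3}$$
Geodesic balls are denoted by $\mathbb B(x,\rho)$.

**Lemma 4.3.** *For each fixed $\rho\ge1$,*
$$N^3\int_J\int_{\mathbb B(x,\rho/N)}|u|^2\longrightarrow0\qquad(N\to\infty),$$
*uniformly over $x\in M$, intervals $J\subset I$ with $|J|\le1/N$, and pairs $(u,n)$ satisfying (4.1) and (4.3).*

*Proof.* Suppose the quantity is at least $2c>0$ along a sequence with $N\to\infty$. We suppress the index of the sequence. Write $\mathbb B=\mathbb B(x,\rho/N)$ and $\ell=N^{-3/2}$.

By Hölder, $N^2\int_{\mathbb B}|u|^2\lesssim\rho^2$, so end segments of $J$ of length $O(\ell)$ are negligible. By pigeonholing, there is an interval $J'$ of length $\ell$, with concentric triple $3J'\subset J$, such that
$$N^2\int_{J'}\int_{\mathbb B}|u|^2\ge c\ell .$$
Let $n_*$ be the value of $n$ at the midpoint of $J'$. Choose a cutoff $\theta\in C_c^\infty(3J')$ with $\theta=1$ on $J'$ and $|\theta'|\lesssim1/\ell$. Then $f=\theta u$ satisfies
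$$(L-n_*)f=e:=i\theta'u+\theta(n-n_*)u .$$

Define a Hilbertian seminorm by
$$\|e\|_*=\sup\big\{|\langle e,\phi\rangle|:\ \phi\in C_c^\infty(\mathbb B(x,N^{-3/4})),\ \|(1-N^{-2}\Delta)^2\phi\|_2\le N^{-1}\big\}.$$
Such $\phi$ satisfy $\|\phi\|_{4/3}\lesssim N^{-7/4}$ and $\|\phi\|_\infty+\|\nabla\phi\|_4\lesssim N$. In particular $\|u\bar\phi\|_{H^1}\lesssim N$. Since $\|n-n_*\|_{H^{-1}}\lesssim\ell$ on $3J'$,
$$\|e(t)\|_*\lesssim\ell^{-1}N^{-7/4}+\ell N\lesssim N^{-1/4}.$$
Plancherel in time now gives
$$\int\Big(\|\hat f(\tau)\|_{H^1}^2+N^{1/2}\|(\tau+\Delta-n_*)\hat f(\tau)\|_*^2\Big)d\tau\lesssim\ell\lesssim N^2\int\|\hat f(\tau)\|^2_{L^2(\mathbb B)}\,d\tau .$$
Hence there are $\tau\in\mathbb R$ and a multiple $\psi$ of $\hat f(\tau)$ such that
$$N\|\psi\|_{L^2(\mathbb B)}=1,\qquad\|\psi\|_{H^1}\lesssim1,\qquad\|(\tau+\Delta-n_*)\psi\|_*\lesssim N^{-1/4}.$$

Rescale by setting
$$\Psi_N(y)=N^{-1}\psi(\exp_x(y/N)),\qquad \nu_N(y)=N^{-2}n_*(\exp_x(y/N)).$$
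The rescaled metrics converge locally smoothly to the Euclidean metric. Along a subsequence, $\Psi_N\to\Psi$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, and $\nu_N\rightharpoonup\nu$ in $L^2_{\rm loc}$. Here $0\ne\Psi\in\dot H^1(\mathbb R^4)$ and $\|\nu\|_2\le B$.

Test against $\phi=N\Phi(N\exp_x^{-1}\cdot)$ with $\Phi\in C_c^\infty(\mathbb R^4)$. A choice with $\langle\Psi,\Phi\rangle\ne0$ shows that $\tau/N^2$ is bounded. Passing to a limit $\lambda$ of $\tau/N^2$, we obtain
$$-\Delta\Psi+\nu\Psi=\lambda\Psi\quad\text{on }\mathbb R^4 .$$
The left side lies in $\dot H^{-1}$. By the sharp Sobolev inequality, its pairing with $\Psi$ is at least $(1-B/\kappa)\|\nabla\Psi\|_2^2>0$. Thus $\lambda\ne0$. It follows that $\Psi\in\dot H^{-1}\cap\dot H^1\subset L^2$, and then that $\lambda>0$. This contradicts (F6). ∎

**Proposition 4.4.** *Under (4.1) and (4.3), the Duhamel term in (2.1) satisfies*
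$$N^{-2}\|P_N\mathcal D\|_{L^\infty(I\times M)}\to0\qquad(N\to\infty),$$
*at a rate depending only on $M$, $\Lambda$ and $B$.*

*Proof.* Fix $(t,x)$ and write
$$N^{-2}P_N\mathcal D(t,x)=\int_0^t\!\int_M\phi(s,y)|u(s,y)|^2\,dy\,ds,$$
where $\phi(s,\cdot)$ is the kernel of $N^{-2}De^{-i(t-s)D}P_N$ at $x$. By (F5),
$$\|\phi(s)\|_\infty+N^{-1}\|\partial_s\phi(s)\|_\infty\lesssim N^3(1+N(t-s))^{-3/2}. \tag{4.4}$$
Let $\gamma\ge1$ be a parameter.

*The region $t-s\ge\gamma/N$.* Put $f=S_{c_1N}u$, $g=u-f$ and $h=\Delta^{-1}g$. The equation gives $g=\Delta^{-1}(1-S_{c_1N})(nu)-ih_s$. Therefore $|u|^2=|f|^2+G+\partial_sH$, where
$$G=|g|^2+2\operatorname{Re}\big(\bar f\,\Delta^{-1}(1-S_{c_1N})(nu)+i\bar f_sh\big),\qquad H=2\operatorname{Im}(\bar fh).$$
We have
$$\|f\|_4+\|nu\|_{4/3}\lesssim1,\qquad\|g\|_2\lesssim N^{-1},\qquad\|h\|_2\lesssim N^{-3},\qquad\|f_s\|_2\lesssim N .$$
Hence $\|G\|_1\lesssim N^{-2}$ and $\|H\|_1\lesssim N^{-3}$. By (F2), $|f|^2$ contributes $O(N^{-10})$. Integrate the term $\partial_sH$ by parts and use (4.4). The whole region contributes $O(\gamma^{-1/2}+N^{-10})$.

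*The region $t-s\le\gamma/N$.* By (F1), $|\phi(s,y)|\le C_\gamma N^3(1+N\operatorname{dist}(x,y))^{-10}$. Since $|u|^2$ is bounded in $L^2$, the complement of $\mathbb B(x,\rho/N)$ contributes at most $C_\gamma\rho^{-8}$. For fixed $\gamma$ and $\rho$, the ball contributes $o(1)$ by Lemma 4.3.

Let $N\to\infty$, then $\rho\to\infty$, and finally $\gamma\to\infty$. ∎

### 4.4. Global bounds and uniqueness

**Proposition 4.5.** *For data as in Theorem 2 and all large $R$, the solutions of $(Z_R)$ are bounded in $H^2\times H^1$ on each compact time interval. The bound depends only on the interval, the norm of the data and the gap in the first inequality of (1.2).*

*Proof.* **Step 1: trapping.** Choose $0<B<\kappa$ with $E(u_0,V_0)+c_0\|u_0\|_2^2<B^2/2$. For large $R$, the conserved quantities of $(Z_R)$ satisfy the same inequality. By (1.1),
$$\Big(1-\frac{\|V\|_2}{\kappa}\Big)\big(\|\nabla u\|_2^2+c_0\|u\|_2^2\big)+\tfrac12\|V\|_2^2\le\tfrac12B^2 .$$
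Since $\|V(0)\|_2<\kappa$, continuity gives $\|V(t)\|_2\le B$ and $\|u(t)\|_{H^1}\le C_B$ for all $t$. So (4.1) and (4.3) hold for all times, with fixed $\Lambda$ and $B$.

**Step 2: non-concentration.** By (2.1), Bernstein and Proposition 4.4, on $[0,T_0]$ we have
$$\|P_Nn\|_\infty\lesssim N\|V(0)\|_{H^1}+o(N^2),$$
uniformly in $R$. Summing over dyadic frequencies shows that the hypothesis of Proposition 4.2 holds, with $N_0$ depending only on $B$ and a bound for $\|V(0)\|_{H^1}$.

**Step 3: the second energy.** Let $F=\|u_t\|_2^2+\frac12\|DV\|_2^2$. Using $Lu_t=nu_t+n_tu$ and $n_t=S_RD\operatorname{Im}V$, we compute
$$\frac d{dt}\|u_t\|_2^2=2\int n_t\big(n|u|^2-\operatorname{Re}(\bar u\Delta u)\big),\qquad\frac d{dt}\tfrac12\|DV\|_2^2=\int n_t\,\Delta|u|^2 .$$
The terms containing $\Delta u$ cancel, so
$$F'=2\int n_t\big(|\nabla u|^2+n|u|^2\big). \tag{4.5}$$
Put $X=(1+F)^{1/2}$. Since $\Delta u=nu-iu_t$, Step 1 gives $X\sim1+\|u\|_{H^2}+\|V\|_{H^1}$. Interpolation then gives $\|u\|_{H^{3/2}}^2+\|n\|_{H^{1/2}}^2\lesssim X$. By (4.5) and Hölder,
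$$X'\lesssim\|\nabla u\|_4^2+X\|u\|_8^2 .$$
Proposition 4.2 on $[0,t]$, for $t\le T_0$, yields
$$X(t)\le C+C\int_0^t(1+\|u\|_8^2)X\,ds,\qquad\int_0^{T_0}\|u\|_8^2\le C .$$
By Gronwall's inequality, $X$ is bounded on $[0,T_0]$ in terms of $X(0)$ and $B$. Since $T_0$ depends only on $M$, Steps 2 and 3 can be iterated. ∎

Suppose that $Lu=nu$ and that $(u,n)$ is bounded in $H^2\times H^1$ on an interval of length at most $1$. Then $nu$ is bounded in $H^{3/4}$, and Lemma 4.1 with $G_0=P_N(nu)$ gives
$$\|P_Nu\|_{L^2L^4}\lesssim N^{-5/4}. \tag{4.6}$$

**Proposition 4.6.** *Solutions of (Z) in $L^\infty(H^2\times H^1)$ are unique.*

*Proof.* We verify (2.3) for $u=u_j$. By (2.2), $\|Lw\|_{L^\infty H^{-1}}\lesssim\delta$, so Lemma 4.1 gives $\|P_Nw\|_{L^2L^4}\lesssim N^{1/2}\delta$. Bernstein, (4.6) and the equation give
$$\|S_Nu\|_{L^\infty L^\infty}\lesssim N^{1/4},\qquad\|S_Nu_t\|_{L^2L^4}\lesssim N^{3/4}.$$
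Let $\|m\|_{\mathcal W^{-1/2}}\le1$, and write
$$\mathcal T_I(m,u,w)=\sum_N\mathcal T_I(m,P_Nu,S_Nw)+\sum_{N\ge2}\mathcal T_I(m,S_{N/2}u,P_Nw).$$
In the $N$th terms, (F2) lets us replace $m$ by $S_{2C_0N}m$. Then $\|m\|_2\lesssim N^{1/2}$ and $\|m_t\|_2\lesssim N^{3/2}$.

The $N$th term of the first sum is $\lesssim N^{1/2}N^{-5/4}N^{1/2}\delta=N^{-1/4}\delta$.

In the second sum, substitute $P_Nw=\Delta^{-1}P_NLw-i\partial_t\Delta^{-1}P_Nw$ and integrate by parts in time. Up to constants, the resulting terms are bounded as follows:

- the term with $Lw$, by $N^{1/2}N^{1/4}N^{-1}\delta$;
- the boundary terms, by $N^{1/2}N^{1/4}N^{-2}\delta$;
- the term with $m_t$, by $N^{3/2}N^{1/4}N^{-2}\delta$;
- the term with $u_t$, by $N^{1/2}N^{3/4}N^{-3/2}\delta$.

Thus every summand is $O(N^{-1/4}\delta)$. By Bernstein it is also $O(TN^3\delta)$. So (2.3) holds with $\epsilon(T)=C\sum_N\min(N^{-1/4},TN^3)$. ∎

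## 5. Proofs of Theorems 1 and 2

Let $\mathcal H=H^1\times L^2$ if $d=3$, and $\mathcal H=H^2\times H^1$ if $d=4$. Uniqueness was proved in Propositions 3.4 and 4.6.

**Existence.** Consider a sequence of solutions of (Z), or of $(Z_R)$ with $R\to\infty$, which is bounded in $L^\infty(I;\mathcal H)$ on a compact interval $I$. The time derivatives are bounded in $H^{-1}\times H^{-1}$. By Arzelà–Ascoli, a subsequence converges uniformly in time in every Sobolev norm of lower order than that of $\mathcal H$. It also converges weakly in $\mathcal H$ along any times $t_k\to t$. The limit solves (Z).

With Propositions 3.5 and 4.5, this produces solutions on the stated intervals, locally bounded in $\mathcal H$ and conserving mass. If $d=4$, they also conserve energy and satisfy (1.2) at all times.

**A norm identity.** If $d=3$, put
$$Q=\|\nabla u\|_2^2+\tfrac12\|V\|_2^2,\qquad\Phi(t)=\int n|u|^2(0)-\int n|u|^2(t).$$
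If $d=4$, put
$$Q=\|\Delta u-nu\|_2^2+\tfrac12\|DV\|_2^2,\qquad\Phi(t)=2\int_0^t\!\!\int n_t\big(|\nabla u|^2+n|u|^2\big).$$
Along any convergent sequence as above, $\Phi_k(t_k)\to\Phi(t)$ whenever $t_k\to t$. For $d=3$, this holds because $u_k(t_k)$ converges strongly in $L^4$ and $n_k(t_k)$ converges weakly in $L^2$. For $d=4$, (4.6) shows that $\nabla u_k$ converges strongly in $L^2L^4$. Also $n_k|u_k|^2$ converges in $C(I;L^2)$, and $\partial_tn_k$ converges weak-$*$ in $L^\infty L^2$.

Solutions of $(Z_R)$ satisfy
$$Q(t)=Q(0)+\Phi(t), \tag{5.1}$$
by energy conservation if $d=3$ and by (4.5) if $d=4$. Their data converge strongly, so lower semicontinuity gives $Q(t)\le Q(0)+\Phi(t)$ for the limit. Now repeat the construction backward from time $t$. By uniqueness it gives the same solution, and hence the reverse inequality. (For $d=3$, do this on subintervals short enough for Proposition 3.5.) So (5.1) holds for (Z). For $d=3$ this is conservation of energy.

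**Continuity.** Suppose the data converge in $\mathcal H$ and $t_k\to t$. By the uniform bounds, compactness and uniqueness, $(u_k,V_k)(t_k)$ converges weakly to $(u,V)(t)$. By (5.1), $Q_k(t_k)\to Q(t)$. Weak convergence and convergence of these norms imply strong convergence in $\mathcal H$. For $d=4$ we use here that $n_ku_k$ converges strongly in $L^2$. A constant sequence of data gives continuity in time. A general sequence gives continuous dependence, uniformly on compact intervals.

**Small mass in dimension three.** Let $y=\|u\|_{H^1}^2+\frac14\|V\|_2^2$. The conservation laws and the Gagliardo–Nirenberg inequality give
$$y\le E+\|u_0\|_2^2+\|u\|_4^4\le C(r)+C\|u_0\|_2\,y^{3/2}.$$
If $\|u_0\|_2$ is small in terms of $r$, a continuity argument bounds $y$ on the whole lifespan. The local existence time depends only on the norm, so the solution is global. This completes the proofs of both theorems. ∎

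## References

[BC] J. Bourgain, J. Colliander, *On wellposedness of the Zakharov system*, Int. Math. Res. Not. (1996).

[BGHN] I. Bejenaru, Z. Guo, S. Herr, K. Nakanishi, *Well-posedness and scattering for the Zakharov system in four dimensions*, Anal. PDE 8 (2015).

[BGT1] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[BGT2] N. Burq, P. Gérard, N. Tzvetkov, *Bilinear eigenfunction estimates and the nonlinear Schrödinger equation on surfaces*, Invent. Math. 159 (2005).

[CHN] T. Candy, S. Herr, K. Nakanishi, *Global wellposedness for the energy-critical Zakharov system below the ground state*, Adv. Math. 384 (2021).

[CN] T. Candy, K. Nakanishi, *Scattering for the 4D Zakharov system below the ground state*, arXiv:2606.19634.

[G] M. Goldberg, *Strichartz estimates for the Schrödinger equation with time-periodic $L^{n/2}$ potentials*, arXiv:0708.1547.

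[GN] Z. Guo, K. Nakanishi, *Small energy scattering for the Zakharov system with radial symmetry*, Int. Math. Res. Not. (2014).

[HV] E. Hebey, M. Vaugon, *Meilleures constantes dans le théorème d'inclusion de Sobolev*, Ann. Inst. H. Poincaré Anal. Non Linéaire 13 (1996).

[IJ] A. Ionescu, D. Jerison, *On the absence of positive eigenvalues of Schrödinger operators with rough potentials*, Geom. Funct. Anal. 13 (2003).

[K1] N. Kishimoto, *Local well-posedness for the Zakharov system on the multidimensional torus*, J. Anal. Math. 119 (2013).

[K2] N. Kishimoto, *Remarks on periodic Zakharov systems*, Electron. J. Differential Equations (2022).

[Ka] L. Kapitanski, *Some generalizations of the Strichartz–Brenner inequality*, Leningrad Math. J. 1 (1990).

[KNS] S. Kinoshita, S. Nakamura, A. Sanwal, *Decoupling inequality for paraboloid under shell type restriction and its application to the periodic Zakharov system*, arXiv:2212.01805.

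[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[MN] N. Masmoudi, K. Nakanishi, *Uniqueness of solutions for Zakharov systems*, Funkcial. Ekvac. 52 (2009).

[So] C. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988).

[SS] C. Sulem, P.-L. Sulem, *Quelques résultats de régularité pour les équations de la turbulence de Langmuir*, C. R. Acad. Sci. Paris 289 (1979).

[SXZ] Y. Song, Y. Xue, R. Zhang, *The quadratic Schrödinger system on $\mathbb T^6$*, arXiv:2610.07821.

[W] J. Wang, *Almost sharp global well-posedness and low-regularity blow-up for the two-dimensional periodic Zakharov system*, arXiv:2611.11048.

[Y] H. Yue, *Global well-posedness for the energy-critical focusing nonlinear Schrödinger equation on $\mathbb T^4$*, J. Differential Equations 280 (2021).
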